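\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\ts}{\par\medskip\noindent{\bf Proof.}\ \ }
\newcommand{\ZZ}{{\bf Z}}\newcommand{\QQ}{{\bf Q}}\newcommand{\RR}{{\bf R}}
\newcommand{\CC}{{\bf C}}\newcommand{\FF}{{\bf F}}\newcommand{\PP}{{\bf P}}
\newcommand{\TT}{{\bf T}}
\newcommand{\cA}{{\mathcal A}}\newcommand{\cC}{{\mathcal C}}
\newcommand{\cM}{{\mathcal M}}\newcommand{\cO}{{\mathcal O}}
\newcommand{\hB}{{\hat B}}\newcommand{\hC}{{\hat C}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\Hom}{\operatorname{Hom}}
\numberwithin{equation}{section}

\begin{document}

\title[Pseudo-automorphisms of the moduli space of cubic surfaces]
{Pseudo-automorphisms of the moduli space of marked cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Naruki's compactification of the moduli space of marked cubic
surfaces is isomorphic in codimension one to an explicit model of the
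Kuga--Sato fourfold of $\Gamma_1(3)$. It follows that a subgroup of index $7$
in $GL_3(\ZZ)$ acts on it by pseudo-automorphisms, that it has infinitely many
extremal effective divisors, and that it is not a Mori dream space. We also
show that its cone of curves is not generated by strata. There are
applications to modular forms on the four-ball, to del Pezzo surfaces of lower
degree and to Chow quotients of Grassmannians.
\end{abstract}

\maketitle

The moduli space of smooth marked cubic surfaces has a smooth projective
$W(E_6)$-equivariant compactification $\cC$, due to Naruki \cite{N}. It is the
analogue for $E_6$ of $\overline M_{0,n}$ \cite{HKT}, and it is the toroidal
compactification \cite{GKS} of the ball quotient of \cite{ACT}. Colombo and
van Geemen \cite{CvG} computed its Chow groups and its Riemann--Roch formula,
with a view to the modular forms of \cite{AF}. To go from there to linear
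systems, one has to know which classes are effective or nef. Schock \cite{S}
answered this for $W(E_6)$-invariant classes, and Casalaina-Martin, Grushevsky
and Hulek \cite{CGH} did so for cubic surfaces with a line. All the cones
found there are polyhedral.

We show that $\cC$ has an infinite group of hidden symmetries. Let $E$ be the
universal elliptic curve over $X_1(3)$. In section \ref{nine} we attach to
each of the $40$ cusps a birational map between $\cC$ and the triple fibre
product of $E$. Our main result, Theorem \ref{main}, lists all prime divisors
of $\cC$ in terms of this fibre product. The list is stable under a subgroup
$\Gamma$ of index $7$ in $GL_3(\ZZ)$. So $\Gamma$ acts on $\cC$ by
pseudo-automorphisms, that is, by birational maps which are isomorphisms in
codimension one (Theorem \ref{psaut}).

In section \ref{eff} we deduce that $\cC$ has infinitely many rigid extremal
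divisors, that its pseudo-effective cone is not polyhedral, and that its Cox
ring is not finitely generated. We also find that a pseudo-automorphism
carries a divisor of nodal cubics to a divisor of cubics with an Eckardt
point. In section \ref{nef} we determine the nef classes in the
$41$-dimensional space spanned by the cusp divisors and the class of the
Allcock--Freitag forms. The answer involves $40$ curves outside the cone
spanned by the strata, so the analogue for $E_6$ of the F-conjecture is false.
For $\overline M_{0,n}$ that conjecture holds if $n\leq 8$, and it was recently
disproved for very large $n$ \cite{A}. Section \ref{app} has the applications.
Among them, Kapranov's Chow quotient of the Grassmannian $G(r,n)$ has a
non-polyhedral pseudo-effective cone whenever $3\leq r\leq n-3$.

The closest earlier results concern $\overline M_{0,n}$. It is not a Mori
dream space for large $n$ by Castravet and Tevelev \cite{CT}, for $n\geq8$ by
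Mullane \cite{Mu}, and for $n=7$ by Braun \cite{B}. Braun's proof starts from
an effective divisor in $|-3K|$. On $\cC$ no positive multiple of $-K$ is
effective, by \cite{S}, but we follow him in recognising divisors by the order
of a tricanonical form. Chen and Coskun \cite{CC} obtained extremal divisors
on $\overline M_{1,n}$ from the group law of the universal elliptic curve. A
model of $\cC$ adapted to a cusp, built from $18$ cross ratios, was studied by
Kitazawa \cite{Ki}.

We do not determine the whole group of pseudo-automorphisms of $\cC$, nor
complete lists of generators for its cones of divisors and of curves.

\section{The cross ratio variety}

\subsection{Six points in the plane.}\label{six}
We work over $\CC$. This section recalls facts from \cite{N} and \cite{CvG};
see also \cite{DO}, \cite{HKT}. The moduli space $\cM^0$ of smooth marked cubic
surfaces parametrizes ordered points $P_1,\ldots,P_6\in\PP^2$, with no three on
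a line and not all on a conic, up to projectivities. We write $[ijk]$ for the
determinant of $P_i,P_j,P_k$. By a {\em cross ratio} we mean that of four of
the points as seen from a fifth. Cross ratios extend to morphisms
$\cC\rightarrow\PP^1$. The group ${\rm Pic}(\cC)$ is free of rank $61$.

The complement of $\cM^0$ in $\cC$ has simple normal crossings. It consists of
$36$ {\em boundary divisors} $B_\alpha\cong\overline M_{0,6}$, indexed by the
positive roots of $E_6$, and $40$ disjoint {\em cusp divisors}
$C_v\cong(\PP^1)^3$. Their sums are $\hB$ and $\hC$. For $\alpha=h_{ijk}$ the
divisor $B_\alpha$ is given by $[ijk]=0$. For $\alpha=h$ it is the locus of six
points on a conic, and for $\alpha=h_{ij}$ it comes from blowing up the
diagonal $P_i=P_j$. The surfaces with an Eckardt point form $45$
{\em tritangent divisors}. The group $W(E_6)$ is transitive on each of these
three sets of divisors.

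\subsection{The finite geometry.}\label{finite}
We have $W(E_6)\times\{\pm1\}=O(\FF_3^5)$. The cusps $v$ are the isotropic
points of $\PP(\FF_3^5)$ and the roots are the points of norm $-1$
(\cite{CvG}, 1.7 and 7.6). Nine roots are perpendicular to $v$. They form three
orthogonal $A_2$'s, and we call them the roots of $v$. Two non-perpendicular
cusps have three roots in common, and two distinct perpendicular cusps have
none. We put
\begin{itemize}
\item $B_v$: the sum of the $B_\alpha$ over the nine roots of $v$;
\item $B'_v$: the sum of the other $27$ boundary divisors;
\item $C_v^\perp$: the sum of the $12$ divisors $C_w$ with $w\perp v$, $w\neq v$;
\item $C'_v$: the sum of the $27$ divisors $C_w$ with $w\not\perp v$.
\end{itemize}
There are $40$ isotropic lines, permuted transitively by $W(E_6)$. Each
contains four cusps and each cusp lies on four of them. Any set of pairwise
perpendicular cusps lies on an isotropic line. A cusp outside an isotropic line
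$\ell$ is perpendicular to exactly one point of $\ell$.

Let $N_v\cong(\ZZ/3)^3$ be the product of the rotation subgroups of the three
$W(A_2)$'s of $v$. The stabilizer of $v$ permutes the three factors
transitively. The group $N_v$ consists of the Eichler transformations at $v$.
So it is transitive on the components of $C'_v$, and its orbits on those of
$C_v^\perp$ are given by the four isotropic lines through $v$.

\subsection{Intersection numbers.}\label{int}
Let $H$ be the pull-back of $\cO(1)$ under the Allcock--Freitag map
$\cC\rightarrow\PP^9$, which contracts the cusp divisors to points. By
\cite{CvG}, 2.4, 2.7 and 7.1, we have for every cusp $v$:
\begin{equation}\label{rel}
4H=\hB+3\hC,\qquad K_\cC=\hC-H,\qquad H=B_v+3C_v+C'_v .
\end{equation}
Moreover $H^4=27$, and $C_v$ has normal bundle $\cO(-1,-1,-1)$. The conormal
bundle of $B_\alpha$ is a non-zero effective $\QQ$-divisor (\cite{CvG}, 3.2,
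4.3, 4.15).

There are two kinds of one-dimensional strata (\cite{CvG}, 3.2, 4.13). The
first kind are rulings $f$ of a cusp divisor $C_v$. The three rulings
correspond to the three $A_2$'s of $v$. One has $B_\alpha\cdot f=1$ if $\alpha$
is in the corresponding $A_2$, and $B_\alpha\cdot f=0$ otherwise. Also
$C_v\cdot f=K_\cC\cdot f=-1$ and $H\cdot f=0$. For the second kind, let
$v\not\perp w$, and let $g_{vw}$ be the intersection of the three boundary
divisors of their common roots. It meets $C_v$ and $C_w$ once, transversally,
and no other cusp divisor. It has $\hB\cdot g_{vw}=-2$, so $H\cdot g_{vw}=1$.

\section{The Kuga--Sato fourfold}

\subsection{The elliptic curve.}\label{ell}
Let $E$ be the plane cubic over $\CC(\mu)$ defined by
$$
(X_0+X_1+X_2)^3=\mu X_0X_1X_2 .
$$
The points $(0:1:-1)$, $\tau=(-1:0:1)$ and $(1:-1:0)$ are collinear flexes. We
take the first as origin. Then $\tau$ has order three, and the line $X_k=0$
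meets $E$ three times in $k\tau$. This is the universal curve over $X_1(3)$.
Its singular fibres are of type $I_3$, $I_1$, $IV^*$ at $\mu=\infty,27,0$, and
$E(\CC(\mu))=\langle\tau\rangle$ \cite{MP}. As $j$ is not constant,
${\rm End}(E)=\ZZ$.

In the chart $\sum X_k=1$ consider the form
$$
\eta^0=\frac{dX_1}{X_1(X_2-X_0)} .
$$
It is the Poincar\'e residue, so it generates the relative dualizing sheaf over
$\mu\neq0$, including $\mu=\infty$. After the base change $\lambda^3=\mu$, the
curve has the model
$$
E_\lambda:\qquad X_0X_1X_2=Y^3,\qquad X_0+X_1+X_2=\lambda Y,
$$
which is smooth for all $\lambda^3\neq27$. The form $\eta=\eta^0/\lambda$ is
given by the same formula in the chart $Y=1$. It is the residue form of this
complete intersection, so it is regular and non-zero also for $\lambda=0$.

\subsection{The abelian threefold.}\label{ab}
Let $L=\{n_1y_1+n_2y_2+n_3y_3:\ n_i\in\ZZ,\ \sum n_i\text{ even}\}$ and put
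$$
\cA=\Hom(L,E)=E^3/E[2].
$$
Here $y_1,y_2,y_3$ are the coordinates on $E^3$, and $E[2]$ is embedded
diagonally. The basis
$$
\chi_1=y_1-y_2,\qquad \chi_2=y_1+y_2,\qquad \chi_3=y_2-y_3
$$
of $L$ identifies $\cA$ with another copy of $E^3$. Every birational self-map
of $\cA$ over $\CC(\mu)$ is biregular. These maps form the group
$$
{\rm Aut}(\cA)=\Hom(L,\langle\tau\rangle)\rtimes GL(L)
\cong(\ZZ/3)^3\rtimes GL_3(\ZZ).
$$
For primitive $\chi\in L$ and $k\in\ZZ/3$ we have a prime divisor
$D_{\chi,k}=\{\chi=k\tau\}$. The group $NS(\cA)$ is ${\rm Sym}^2L$, and
$D_{\chi,k}$ has class $\chi^2$. As quadratic forms on $L^\vee_\RR$, effective
classes are positive semidefinite, and the positive definite classes are the
ample ones.

The function field of $\cA$ is that of a complex fourfold. On it we have the
rational tricanonical form
$$
\Theta=(\eta_1\wedge\eta_2\wedge\eta_3\wedge d\lambda)^{\otimes3}
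=\tfrac1{27}\,\mu^{-5}(\eta^0_1\wedge\eta^0_2\wedge\eta^0_3\wedge d\mu)^{\otimes3},
$$
where the index $j$ denotes pull-back by $\chi_j$. The group ${\rm Aut}(\cA)$
preserves $\Theta$ up to sign.

\subsection{Valuations.}\label{val}
We identify prime divisors on models of this fourfold with their valuations,
which have value group $\ZZ$. A {\em horizontal} divisor is a prime divisor of
the $\CC(\mu)$-variety $\cA$. For $\mu_0\in\CC^*$ the fibre of the triple fibre
product over $\mu_0$ is irreducible. For $\mu_0=0$ we take the image of $E_0^3$
in the quotient of the family $E_\lambda^3$ by the Galois group of
$\lambda^3=\mu$. We call these divisors the {\em finite fibres}.

At the two multiplicative fibres put $(s,n)=(1/\mu,3)$ and $(s,n)=(\mu-27,1)$
respectively. The curve has a semistable fibre $I_n$ at $s=0$. So the triple
fibre product is toroidal there, with the fibre as boundary, and its log
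canonical sheaf is generated by
$$
\theta=\eta^0_1\wedge\eta^0_2\wedge\eta^0_3\wedge ds/s .
$$
Hence a divisorial valuation $\nu$ with $\nu(s)>0$ has $\ord_\nu\theta\geq-1$,
with equality exactly when $\nu$ is toroidal.

The toroidal valuations correspond to the rational points of the product of
three copies of the dual graph of $I_n$, that is, to
$x\in L^\vee_\QQ/nL^\vee$. We denote them by $\nu^\infty_x$ and $\nu^{27}_x$.
In the Tate uniformization of $\cA$ they are the monomial valuations which give
the character $\chi$ the value $x(\chi)\nu(s)$. Here $\nu(s)$ is the
{\em denominator} of $x$, that is, its order modulo $L^\vee$. Thus $GL(L)$ acts
linearly on the index $x$, and a translation of $\cA$ adds an element of
$L^\vee$ to it. The finite fibre over $27$ is $\nu^{27}_0$.

\subsection{Lemma.}\label{orders}
Let $\nu$ be a divisorial valuation of the function field of $\cA$.
\begin{enumerate}
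\item We have $\ord_\nu\Theta\leq0$ if and only if $\nu$ is a horizontal
divisor, a finite fibre, or $\nu^\infty_x$ with $x\in L^\vee$. The order is
$-1$ in the last case and $0$ in the other two.
\item We have $\ord_\nu\Theta=1$ if and only if $\nu=\nu^\infty_x$ with $x$ of
denominator $2$.
\item If $\ord_\nu\Theta=3$ and $\nu(\mu-27)\geq2$, then $\nu=\nu^{27}_x$ with
$x$ of denominator $2$.
\end{enumerate}

\ts
Over $\mu\neq27,\infty$ we use as a model the quotient of the smooth family
$E_\lambda^3$ by $(\lambda,Y)\mapsto(\zeta^2\lambda,\zeta Y)$, where
$\zeta^3=1$. On the family $\Theta$ is regular and nowhere zero. The fixed
points are the $27$ points with $\lambda=0$ and $Y=0$ in each factor, and the
weights there are $(1,1,1,2)$. So $\Theta$ has order $0$ along every prime
divisor of the quotient, and these are the horizontal divisors and the finite
fibres over $\mu_0\neq27$. The singularities $\frac13(1,1,1,2)$ have minimal
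discrepancy $2/3$. Hence $\ord_\nu\Theta\geq2$ for every other $\nu$ centred on
this model.

Up to a unit, $\Theta$ equals $s^2\theta^{\otimes3}$ at $\mu=\infty$ and
$s^3\theta^{\otimes3}$ at $\mu=27$. A toroidal valuation with denominator $d$
therefore gives order $2d-3$ at $\infty$ and $3d-3$ at $27$. Any other
valuation with $\nu(s)>0$ gives order at least $2\nu(s)$ at $\infty$ and at
least $3\nu(s)$ at $27$. The three statements follow.
\qed

\section{Nine points on a line}\label{nine}

\subsection{The torus.}\label{torus}
From now on $v=[123.456]$ is the cusp whose $A_2$'s are
$\{h_{12},h_{23},h_{13}\}$, $\{h_{45},h_{56},h_{46}\}$ and
$\{h,h_{123},h_{456}\}$. Take $P_1,P_2,P_3$ to be the coordinate points. Let
$P_4,P_5,P_6$ be the rows of a matrix $(p_{ik})$, $i,k\in\ZZ/3$, with cofactors
$q_{ik}$. Up to sign, the $p_{ik}$ and $q_{ik}$ are the $18$ determinants
$[ijk]$ other than $[123]$ and $[456]$. Put
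$$
a_j=\prod_ip_{i,i+j},\qquad b_j=\prod_ip_{i,j-i},\qquad\text{so that}\quad
p_{ik}q_{ik}=a_{k-i}-b_{k+i}.
$$
These are the six terms of $\det(p_{ik})$. They identify the torus of matrices
with non-zero entries, modulo scaling of rows and columns, with
$$
\TT=\{(a_0:a_1:a_2:b_0:b_1:b_2):\ a_0a_1a_2=b_0b_1b_2\neq0\}.
$$
This is the torus of Perazzo's classical cubic fourfold, and $\cM^0$ is open in
it. We write
$$
\Pi=a_0a_1a_2=\prod p_{ik},\qquad
R=\prod_{j,l}(a_j-b_l)=\prod p_{ik}q_{ik}.
$$

Let $U(t)=\prod(t-a_j)$ and $V(t)=\prod(t-b_j)$. The cubic map $U/V$ has
fibres $\{a_j\}$ and $\{b_j\}$. Expanding $U-V$ shows that its fibre over $1$
is
$$
c_0=\Pi\det(1/p_{ik})/\det(p_{ik}),\qquad c_1=0,\qquad c_2=\infty .
$$
The vanishing of $\det(1/p_{ik})$ says that the six points lie on a conic. So
$c_0/a_0$ is a unit on $\cM^0$, as are the functions $(a_j-b_l)/a_j$ and the
characters of $\TT$.

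\subsection{A map from $\cA$ to $\TT$.}
Let $\wp:E\rightarrow\PP^1$ be the quotient by $\pm1$. For
$(y_1,y_2,y_3)\in E^3$ put
\begin{equation}\label{abc}
a_j=\wp(y_1+j\tau),\qquad b_j=\wp(y_2+j\tau),\qquad c_j=\wp(y_3+j\tau).
\end{equation}
These triples are fibres of the cubic map
$E/{\pm}\rightarrow(E/\langle\tau\rangle)/{\pm}$. Choose the coordinate on
$\PP^1$ with $c_1=0$ and $c_2=\infty$. Then $U/V$ has the same value at $0$ and
at $\infty$, which means that $\prod a_j=\prod b_j$. Translating all $y_i$ by
the same point of order two moves the nine points by a projectivity. So we
obtain a rational map $\psi:\cA\dashrightarrow\TT$.

The following operations on the matrix correspond under $\psi$ to
automorphisms of $\cA$, as one reads off from the definition of $a_j$ and
$b_j$:
\begin{equation}\label{sym}
\begin{array}{lll}
p_{ik}\mapsto p_{i+1,k}:&\quad&(y_1,y_2,y_3)\mapsto(y_1-\tau,y_2+\tau,y_3),\\
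p_{ik}\mapsto p_{-i,k}:&&(y_1,y_2,y_3)\mapsto(y_2,y_1,y_3),\\
p_{ik}\mapsto p_{i,-k}:&&(y_1,y_2,y_3)\mapsto(-y_2,-y_1,y_3),\\
p_{ik}\mapsto p_{ki}:&&(y_1,y_2,y_3)\mapsto(-y_1,y_2,y_3).
\end{array}
\end{equation}
The first three are permutations of the six points, and they fix the cusp $v$.

For points $a,b$ of $\PP^1$ we write $[ab]$ for their determinant, which is
$a-b$ in an affine chart. On $E\times E$ the divisor of $[\wp(y)\wp(y')]$ is
$\{y=y'\}+\{y=-y'\}$. For two triples we put
$$
X_k(a,b)=\prod_j[a_jb_{j+k}],\qquad X(a,b)=(X_0:X_1:X_2),\qquad
\bar b_j=b_{-j}.
$$

\subsection{Proposition.}\label{bir}
For the points \eqref{abc} we have, as points of the plane cubic $E$,
$$
X(a,b)=\chi_1,\qquad X(a,\bar b)=\chi_2,\qquad X(b,c)=\chi_3 .
$$
In particular $\psi$ is birational.

\ts
The divisor of $X_k(a,b)$ is
$3\{y_1-y_2=k\tau\}+\sum_l\{y_1+y_2=l\tau\}$, and the sum does not depend on
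$k$. So the ratios of the $X_k(a,b)$ agree, up to constants, with the ratios of
the coordinates of the point $y_1-y_2$. For $y_1=y_2$ we find
$X(a,b)=(0:1:-1)$, and for $y_1-y_2=\tau$ we find $(-1:0:1)$. Thus the
constants are $1$. The other two formulas are the same statement for the pairs
$(y_1,-y_2)$ and $(y_2,y_3)$.

Therefore $\mu=(\sum X_k)^3/\prod X_k$ and the points $\chi_j$ are given by
rational functions on $\TT$. So $\psi$ has a rational left inverse. Both sides
have dimension four, hence $\psi$ is birational.
\qed

\subsection{Proposition.}\label{form}
Let $\omega_\TT$ be an invariant volume form on $\TT$. Then $\Theta$ is a
non-zero constant multiple of $(\Pi\,\omega_\TT)^{\otimes3}/R$.

\ts
We ignore non-zero complex constants. Write $X_k=X_k(a,b)$ and
$X'_k=X_k(a,\bar b)$. Then $\prod X_k=\prod X'_k=R$. With $e_i$ the elementary
symmetric functions, both $\sum X_k$ and $\sum X'_k$ are equal to
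$$
3e_3(a)-e_2(a)e_1(b)+e_1(a)e_2(b)-3e_3(b).
$$
Put $Y=\sum X_k/\lambda$, so that $Y^3=R$.

{\em The factor $\eta_1\wedge\eta_2\wedge d\lambda$.}
By Proposition \ref{bir}, the $X_k$ and $X'_k$ map the space of six points
$(a,b)$ onto a dense subset of the cubic threefold
$\sum X_k=\sum X'_k$, $\prod X_k=\prod X'_k$. So they span the
five-dimensional space of invariants of degree one of six points on $\PP^1$.
The threefold is therefore the GIT quotient, which is the Segre cubic
\cite{DO}. In the chart $Y=1$ we have
\begin{align*}
\eta_1\wedge\eta_2\wedge d\lambda
&=\frac{dX\,dX'\,d\lambda}
{d(\prod X_k)\,d(\sum X_k-\lambda)\,d(\prod X'_k)\,d(\sum X'_k-\lambda)}\\
&=\frac{dX\,dX'}
{d(\prod X_k)\,d(\prod X_k-\prod X'_k)\,d(\sum X_k-\sum X'_k)} .
\end{align*}
This is $\sigma/Y^2$, where $\sigma$ is the residue form of the Segre cubic.
Both $\sigma$ and $da\,db/{\rm vol}(PGL_2)$ generate $K\otimes\cO(2)$ on the
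stable locus, which is the complement of the ten nodes. Hence they agree up to
a constant.

{\em The factor $\eta_3$.}
Fix general $y_1,y_2$ and let $y_3$ vary. The map $y_3\mapsto(c_1,c_2)$ is
injective. Its image is the curve of bidegree $(2,2)$ defined by
$$
J(c_1,c_2)=\frac{U(c_1)V(c_2)-U(c_2)V(c_1)}{c_1-c_2}=0 ,
$$
and this curve is smooth because it has geometric genus one. So $\eta_3$ is a
multiple of $\kappa=dc_1\,dc_2/dJ$. We compute the factor at $y_3=y_2$.

Let the $c_j$ be the roots of $V-\epsilon U$, and put
$\Delta=\prod(b_j-b_{j+1})$. To first order
$c_j=b_j+\epsilon U(b_j)/V'(b_j)$. At $\epsilon=0$ we get
$$
\kappa=\frac{dc_1}{\partial J/\partial c_2}
=\frac{U(b_1)\,d\epsilon}{V'(b_1)}\cdot\frac{b_1-b_2}{U(b_1)V'(b_2)}
=\frac{d\epsilon}{\Delta}.
$$
As $\prod U(b_j)=-R$ and $\prod V'(b_j)=-\Delta^2$, the leading terms of
$X_0(b,c)$, $X_1(b,c)$, $X_2(b,c)$ are $-\epsilon^3R/\Delta^2$, $\Delta$,
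$-\Delta$. At the origin of $E_\lambda$ the function $u=Y/X_1$ is a local
parameter, with $u^3=X_0X_2/X_1^2$, and $\eta=du$ at that point. At the point
$\chi_3$ the leading term of $u^3$ is thus $\epsilon^3R/\Delta^3$. We conclude
that $\eta_3^3=R\kappa^3$, so $\eta_3=Y\kappa$ along the curve.

Multiplying the two factors gives
$$
\eta_1\wedge\eta_2\wedge\eta_3\wedge d\lambda
=\frac{da\,db\,dc_1\,dc_2}{Y\,dJ\;{\rm vol}(PGL_2)} .
$$
Now normalize $(c_1,c_2)=(0,\infty)$. Then $J$ becomes $\prod a_j-\prod b_j$,
and the right hand side becomes $\Pi\,\omega_\TT/Y$.
\qed

\subsection{Proposition.}\label{div}
The divisor of $\Theta$ on $\cC$ is $3C_v+C'_v-B'_v$.

\ts
The form $\omega_0=d^2P_1\cdots d^2P_6/{\rm vol}(PGL_3)$ has weight three in
each point. It has no zeros on the configurations which contain a projective
frame. In the coordinates of \ref{torus} it is $\Pi\,\omega_\TT$. By
Proposition \ref{form}, up to a constant,
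$$
\Theta=\omega_0^{\otimes3}\Big/\prod_{ijk\neq123,\,456}[ijk].
$$
So $\Theta$ has no zeros or poles on $\cM^0$. Its order is $0$ along
$B_\alpha$ for $\alpha=h,h_{123},h_{456}$, and $-1$ for the other
$\alpha=h_{ijk}$. For $\alpha=h_{ij}$ the form $\omega_0$ has a simple zero
along $B_\alpha$. The denominator vanishes there to order $3$ if $i,j$ lie in
the same one of the triples $123$, $456$, and to order $4$ otherwise. Thus the
boundary part of the divisor is $-B'_v$.

Let $w$ be any cusp. The divisor of $\Theta$ has degree $-3$ on each of the
three rulings of $C_w$. Adding these three relations gives
$$
3\ord_{C_w}\Theta=9+\sum_{\alpha\text{ root of }w}\ord_{B_\alpha}\Theta .
$$
The right hand side is the number of common roots of $v$ and $w$. By
\ref{finite} it is $9$ for $w=v$, it is $3$ for $w\not\perp v$, and it is $0$
otherwise.
\qed

\subsection{Three cross ratios.}\label{three}
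For $i\in\ZZ/3$ put $\phi_{ik}=p_{ik}q_{i+1,k}$. Then $\sum_k\phi_{ik}=0$. The
point $\phi_i=(\phi_{i0}:\phi_{i1}:\phi_{i2})$ on this line is a cross ratio:
that of $P_1,P_2,P_3$ and row $i+2$, as seen from row $i$. We have
\begin{equation}\label{prod}
\phi_{0k}\phi_{1k}\phi_{2k}=\prod_i(a_{k-i}-b_{k+i})=X_k(a,\bar b).
\end{equation}

\subsection{Lemma.}\label{27}
The function $\mu-27$ vanishes along $C_v$ to order at least two.

\ts
Consider a rational function on $\cC$ of the form $\prod[ijk]^{e_{ijk}}$. Its
divisor has degree zero on the ruling of $C_v$ which corresponds to
$\{h,h_{123},h_{456}\}$. So its order along $C_v$ is $e_{123}+e_{456}$. In
particular the functions $\phi_{ik}/\phi_{il}$ have order zero along $C_v$. For
$i\neq j$ and $k\neq l$, with $i',k'$ the remaining indices, the Pl\"ucker
relations give
$$
\frac{p_{ik}p_{jl}}{p_{il}p_{jk}}-1=\pm\frac{q_{i'k'}[123]}{p_{il}p_{jk}},
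\qquad
\frac{q_{ik}q_{jl}}{q_{il}q_{jk}}-1=\pm\frac{p_{i'k'}[456]}{q_{il}q_{jk}} .
$$
Both functions vanish along $C_v$. Hence $\phi_0=\phi_1=\phi_2$ on $C_v$.

Let $\Lambda=\{z_0+z_1+z_2=0,\ z_0z_1z_2\neq0\}\subset\PP^2$. We have shown
that $(\phi_0,\phi_1,\phi_2)$ maps the generic point of $C_v$ into the small
diagonal of $\Lambda^3$. By \eqref{prod}, $\mu$ is the pull-back of the regular
symmetric function
$$
\Big(\sum_k\phi_{0k}\phi_{1k}\phi_{2k}\Big)^3\Big/\prod_{i,k}\phi_{ik}
$$
on $\Lambda^3$. It equals $27$ on the diagonal, since $\sum z_k^3=3z_0z_1z_2$
on $\Lambda$. Along the diagonal its three partial derivatives are equal, by
symmetry, and their sum is zero. So they all vanish, and the function minus
$27$ lies in the square of the ideal of the diagonal.
\qed

\section{The pseudo-automorphisms}

We identify the function fields of $\cC$ and $\cA$ by means of $\psi$. Let
$x_0\in\frac12L^\vee$ be the functional $\sum n_iy_i\mapsto n_3/2$.

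\subsection{Theorem.}\label{main}
The prime divisors of the cross ratio variety $\cC$ are exactly the following:
\begin{enumerate}
\item the horizontal divisors of $\cA$ and the finite fibres;
\item the $\nu^\infty_x$ with $x\in L^\vee/3L^\vee$, which are the $27$
components of $B'_v$;
\item the $\nu^\infty_x$ with $x\in(x_0+L^\vee)/3L^\vee$, which are the $27$
components of $C'_v$;
\item $\nu^{27}_{x_0}$, which is $C_v$.
\end{enumerate}
The polar divisor of $\mu$ on $\cC$ is $B'_v+2C'_v$, and $N_v$ acts on $\cA$ by
translations.

\ts
Let $\nu$ be a divisorial valuation which is not a prime divisor of $\cC$, and
let $\delta\geq1$ be its discrepancy over $\cC$. As $B'_v$ has simple normal
crossings, $\nu(B'_v)\leq\delta+1$. Proposition \ref{div} gives
$$
\ord_\nu\Theta=3\delta+\nu(3C_v+C'_v-B'_v)\geq2\delta-1\geq1 .
$$
So the valuations with $\ord_\nu\Theta\leq0$ are precisely the prime divisors
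of $\cC$ other than $C_v$ and the components of $C'_v$. Those of order $-1$ are
the components of $B'_v$. Comparison with Lemma \ref{orders}(1) gives the
divisors in (1) and (2).

By Lemma \ref{orders}(2), the components of $C'_v$ are of the form
$\nu^\infty_x$ with $x$ of denominator $2$. By Lemmas \ref{27} and
\ref{orders}(3), we have $C_v=\nu^{27}_x$ with $x$ of denominator $2$. This
gives the polar divisor of $\mu$. It remains to find the indices $x$.

Let $g\in W(E_6)$ fix $v$. Then $g$ preserves $B'_v+2C'_v$. So $g^*\mu$ has no
horizontal pole, and therefore it lies in $\CC(\mu)$. Thus $g$ permutes the
fibres of $\mu$ birationally. A birational map of abelian varieties is a group
isomorphism followed by a translation. Hence conjugation by $g$ takes
translations of $\cA$ to translations. The cyclic permutation of
$P_4,P_5,P_6$ is a translation by \eqref{sym}, and its conjugates by such $g$
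generate $N_v$. So $N_v$ acts by translations.

As $N_v$ is transitive on the $27$ components of $C'_v$, their indices lie in
one coset of $L^\vee$, and so they fill it. This coset and the index of $C_v$
are non-zero elements of $\frac12L^\vee/L^\vee=\Hom(L,\ZZ/2)$. Both are fixed
by the second and third maps in \eqref{sym}. These send $\chi_3$ to
$\chi_3+\chi_1$ and to $\chi_3-\chi_2$. So a homomorphism $L\rightarrow\ZZ/2$
fixed by both vanishes on $\chi_1$ and $\chi_2$. The only non-zero one is the
class of $x_0$.
\qed

\subsection{Remark.}
The theorem gives the Picard number as $6+1+53+1=61$. The terms come from
$NS(\cA)$, the class of a fibre, and the extra components over $\infty$ and
over $27$. This agrees with \cite{CvG}, Theorem 2.4.

\subsection{Theorem.}\label{psaut}
Let $\Gamma\subset GL(L)\cong GL_3(\ZZ)$ be the subgroup of index $7$ which
preserves the homomorphism $\sum n_iy_i\mapsto n_3\bmod2$. The group of
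pseudo-automorphisms of $\cC$ which fix the function $\mu$ is
$$
\Hom(L,\langle\tau\rangle)\rtimes\Gamma\cong(\ZZ/3)^3\rtimes\Gamma .
$$

\ts
A birational self-map of $\cC$ is a pseudo-automorphism if and only if it
permutes the valuations of the prime divisors of $\cC$. The birational maps
which fix $\mu$ form the group ${\rm Aut}(\cA)$. This group preserves $\mu$ and
$\pm\Theta$, so by Lemma \ref{orders}(1) it permutes the divisors in
\ref{main}(1) and (2). By \ref{val}, an element preserves the sets in
\ref{main}(3) and (4) exactly when its linear part fixes $x_0$ modulo $L^\vee$.
The index is $7$ because $GL_3(\ZZ)$ is transitive on the non-zero elements of
$\Hom(L,\ZZ/2)$.
\qed

\section{Effective divisors}\label{eff}

By Theorem \ref{main}, every $D_{\chi,k}$ is a prime divisor of $\cC$. We first
locate the classical divisors among them. Put
$$
z_1=y_1+y_3,\qquad z_2=-y_1+y_3,\qquad z_3=y_2-y_3,\qquad z_4=-y_2-y_3 .
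$$
These span $L$, and their sum is zero.

\subsection{Proposition.}\label{dict}
\begin{enumerate}
\item The $D_{z_i,k}$ are the $12$ components of $C_v^\perp$. For fixed $i$,
the three corresponding cusps form, together with $v$, an isotropic line
$\ell_i$.
\item The $D_{\chi,k}$ with $\chi=y_1-y_2,\ y_1+y_2,\ 2y_3$ are the nine
components of $B_v$.
\item The divisor $D_{2y_1,-1}$ is a tritangent divisor.
\end{enumerate}

\ts
We use the units of \ref{torus}. On $D_{z_i,k}$ one of the points $a_j$, $b_j$
coincides with $c_1$, so some character of $\TT$ has non-zero order there. On
$D_{y_1\pm y_2,k}$ some $a_j$ equals some $b_l$, and on $D_{2y_3,k}$ two of the
$c_j$ coincide. In these cases one of the units
$$
\frac{a_j-b_l}{a_j}=\pm\frac{[a_jb_l][c_1c_2]}{[a_jc_1][b_lc_2]},\qquad
\frac{c_0}{a_0}=\frac{[c_0c_1][a_0c_2]}{[c_0c_2][a_0c_1]}
$$
has a zero or a pole. So these $21$ horizontal divisors lie outside $\cM^0$. By
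Theorem \ref{main} they are the $21$ components of $B_v+C_v^\perp$.

The characters of $\TT$ have order zero along the components of $B_v$. Indeed,
they are monomials in the $p_{ik}$ of degree zero in each column. For
$\alpha=h_{12},h_{23},h_{13}$ the entries of one column vanish simply on
$B_\alpha$, and for the other six roots of $v$ no entry vanishes. Thus the $12$
divisors $D_{z_i,k}$ are the cusp divisors, and (2) follows. The group $N_v$
acts by translations, so it preserves each triple $\{D_{z_i,k}\}_k$. Now (1)
follows from \ref{finite}.

The horizontal divisor $D_{2y_1,-1}$ is not among these $21$, so it meets
$\cM^0$. On it $a_0=a_1$, that is,
$p_{00}p_{11}p_{22}=p_{01}p_{12}p_{20}$. This says that the lines $P_3P_4$,
$P_1P_5$, $P_2P_6$ are concurrent. Their common point is an Eckardt point.
\qed

\subsection{Restriction to $\cA$.}\label{res}
Taking the horizontal part of a divisor defines a homomorphism
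$$
\rho:{\rm Pic}(\cC)\longrightarrow NS(\cA)={\rm Sym}^2L .
$$
It is surjective by Theorem \ref{main}. If $D$ is effective, then $\rho(D)$ is
positive semidefinite. By continuity the same holds for pseudo-effective $D$.

Conversely, suppose that $\rho(D)$ is positive definite. Then
$D+N(B'_v+2C'_v)$ is effective for all large $N$. Indeed, an ample line bundle
on $\cA$ has a non-zero section. So $D$ is equivalent to a divisor whose
negative part lies in fibres of $\mu$, and all fibres are equivalent to
$B'_v+2C'_v$.

\subsection{Theorem.}\label{cone}
\begin{enumerate}
\item Let $\chi=\sum n_iy_i\in L$ be primitive and let $k\in\ZZ/3$. Then
$D_{\chi,k}$ is the image under a pseudo-automorphism of a boundary divisor if
$n_3$ is even, and of a cusp divisor if $n_3$ is odd. It is rigid and spans an
extremal ray of the pseudo-effective cone of $\cC$.
\item The $36$ boundary divisors and the $45$ tritangent divisors lie in one
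orbit of the group of pseudo-automorphisms.
\item The image under $\rho$ of the pseudo-effective cone is a dense subcone of
the cone of positive semidefinite ternary forms.
\item The pseudo-effective cone of $\cC$ is not polyhedral, the Cox ring of
$\cC$ is not finitely generated, and $\cC$ is not a Mori dream space.
\end{enumerate}

\ts
The group $GL(L)$ is transitive on primitive vectors. The stabilizer of such a
vector has two orbits on the non-zero homomorphisms $L\rightarrow\ZZ/2$,
distinguished by their value on it. So $\Gamma$ has two orbits on primitive
vectors, distinguished by the parity of $n_3$. Translations change $k$
arbitrarily. The first assertion of (1) now follows from Theorem \ref{psaut}
and Proposition \ref{dict}. So does (2), because $2y_1$ has $n_3=0$.

By \ref{int}, a boundary or cusp divisor has negative degree on the general
complete intersection curves inside it. A prime divisor covered by such curves
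is rigid and extremal (\cite{CC}, Lemma 4.1). Pseudo-automorphisms act linearly
on ${\rm Pic}(\cC)$ and preserve spaces of sections, so they preserve both
properties. This completes (1).

The forms $\chi^2=\rho(D_{\chi,k})$ generate a dense subcone of the positive
semidefinite cone. With \ref{res} this gives (3). A linear image of a
polyhedral cone is closed and polyhedral, and the semidefinite cone is not
polyhedral. So the pseudo-effective cone is not polyhedral. The rest of (4)
follows from \cite{HK}.
\qed

\section{Nef divisors and the Riemann--Roch formula}\label{nef}

\subsection{Lemma.}\label{hesse}
For each isotropic line $\ell$ there is an irreducible curve
$Z_\ell\subset\cC$ with $H\cdot Z_\ell=3$, with $C_w\cdot Z_\ell=1$ for
$w\in\ell$, and with $C_w\cdot Z_\ell=0$ for $w\notin\ell$.

\ts
We use the description of a tritangent divisor in \cite{CvG}, 6.3 and 6.4.
Consider the $12$ root planes of $D_4$ in $\PP^3$. Blow up the $12$ points
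which lie on six planes, and then the $16$ lines on which the three planes of
an $A_2$ meet. The result is a tritangent divisor. The cusp divisors which meet
it cut out the $16$ exceptional divisors over the lines. The class $H$
restricts to the class of cubics through the $12$ points.

Identify the roots of $D_4$ with the $24$ Hurwitz units. Left multiplication by
a unit $\omega$ of order three has two eigenlines in $\PP^3$; choose one. Two
roots have proportional restrictions to it if and only if they lie in the same
hexagon $\{\pm\alpha,\pm\omega\alpha,\pm\omega^2\alpha\}$, and no root
restricts to zero. So the eigenline meets the root planes in four points, each
lying on exactly the three planes of an $A_2$. It thus misses the $12$ points
and meets four of the $16$ lines.

Its strict transform $Z$ has $H\cdot Z=3$. It meets four cusp divisors, once
each, and it lies in no boundary or cusp divisor. If $w$ is one of these four
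cusps, the relation $H=B_w+3C_w+C'_w$ forces $C'_w\cdot Z=0$. So the four cusps
are pairwise perpendicular and form an isotropic line. The other lines are
obtained by applying $W(E_6)$.
\qed

\subsection{Theorem.}\label{nefthm}
A real divisor class $D=kH-\sum_wm_wC_w$ is nef if and only if
\begin{enumerate}
\item $m_w\geq0$ for every cusp $w$;
\item $m_w+m_{w'}\leq k$ whenever $w\not\perp w'$;
\item $\sum_{w\in\ell}m_w\leq3k$ for every isotropic line $\ell$.
\end{enumerate}
The class of $Z_\ell$ is not in the cone spanned by the one-dimensional strata
of $\cC$.

\ts
The three conditions say that $D$ is non-negative on the rulings, on the curves
$g_{ww'}$ and on the curves $Z_\ell$. So they are necessary. The class
$H-\sum_{w\in\ell}C_w$ satisfies (1) and (2) and has degree $-1$ on $Z_\ell$.
This proves the last assertion.

Now assume (1)--(3). If $D\neq0$ then $k>0$, and we may take $k=1$. The cone of
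curves of $\overline M_{0,6}$ is generated by its one-dimensional strata
\cite{KM}, and the same holds for $(\PP^1)^3$. So $D$ is nef on every boundary
and cusp divisor. As in \cite{GKM}, it is then enough to write $D$ as an
effective combination of these divisors.

By (1) and (2) we have $m_w\leq1$ for all $w$. The cusps with $m_w>1/2$ are
pairwise perpendicular, so they lie on an isotropic line
$\ell=\{w_1,\ldots,w_4\}$. By (3) we can choose numbers $\beta_i$ with
$$
m_{w_i}/3\leq\beta_i\leq1/2,\qquad\sum\beta_i=1 .
$$
By \eqref{rel},
$$
D=\sum_i\beta_i(B_{w_i}+3C_{w_i}+C'_{w_i})-\sum_wm_wC_w .
$$
The coefficient of $C_{w_i}$ is $3\beta_i-m_{w_i}\geq0$. A cusp $w\notin\ell$
is perpendicular to exactly one $w_i$, and the coefficient of $C_w$ is
$1-\beta_i-m_w\geq0$.
\qed

\subsection{Corollary.}\label{rr}
Let $k$ and $m_w\geq0$ be integers. Suppose that $m_w+m_{w'}\leq k-1$ whenever
$w\not\perp w'$, and that $\sum_{w\in\ell}m_w\leq3k-1$ for all isotropic lines
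$\ell$. Then $D=kH-\sum m_wC_w$ has no higher cohomology, and
$$
h^0(\cC,D)=\tfrac98k^4+\tfrac94k^3+\tfrac{27}8k^2+\tfrac94k+1
-\sum_w\binom{m_w+1}{2}^2 .
$$

\ts
The class $D-K_\cC=(k+1)H-\sum(m_w+1)C_w$ is nef by Theorem \ref{nefthm}. We
check that every nef class $H-\sum r_wC_w$ is big. Its fourth power is
$27-6\sum r_w^4$. Let $r=\max r_w$. If $r\leq1/2$, then $\sum r_w^4\leq5/2$.
Otherwise, take an isotropic line containing all $w$ with $r_w>1/2$. It
contributes at most $3r^3$ to the sum. The $27$ cusps not perpendicular to a
maximal one contribute at most $27(1-r)^4$, and the remaining nine at most
$9/16$. This bound is convex in $r\in[1/2,1]$, and it is less than $4$ at both
ends. So the fourth power is positive.

The higher cohomology now vanishes by the Kawamata--Viehweg theorem. The
polynomial in $k$ is $\chi(kH)$ (\cite{CvG}, Theorem 6.2). Subtracting
$m_wC_w$ lowers the Euler characteristic by
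$\sum_{j<m_w}\chi((\PP^1)^3,\cO(j,j,j))=\sum_{j<m_w}(j+1)^3=\binom{m_w+1}{2}^2$.
\qed

\section{Applications}\label{app}

\subsection{Modular forms.}
The sections of $kH$ are modular forms on the four-ball \cite{AF}. The sections
of $kH-\sum m_wC_w$ are those which vanish to order at least $m_w$ at each cusp
$w$. Corollary \ref{rr} counts them when the orders are small. For larger
orders we get a non-linear bound. With the lines $\ell_i$ of Proposition
\ref{dict}, put
$$
t_i=3k-\sum_{w\in\ell_i,\ w\neq v}m_w\qquad(i=1,\ldots,4).
$$

\subsection{Theorem.}\label{forms}
If $kH-\sum m_wC_w$ is effective, then the quadratic form $\sum t_iz_i^2$ is
positive semidefinite on the hyperplane $\sum z_i=0$. In particular
$$
t_1t_2t_3+t_1t_2t_4+t_1t_3t_4+t_2t_3t_4\geq0 .
$$
Conversely, every $t\in\ZZ^4$ for which the form is positive definite comes
from a non-zero modular form. The algebra
$$
\bigoplus_{k,\,m_w\geq0}H^0\Big(\cC,\;kH-\sum_wm_wC_w\Big)
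$$
is not finitely generated.

\ts
By \eqref{rel} and Proposition \ref{dict},
$$
\rho(H)=\rho(B_v)=3\big((y_1-y_2)^2+(y_1+y_2)^2+4y_3^2\big)=3\sum z_i^2 .
$$
Hence $\rho(kH-\sum m_wC_w)=\sum t_iz_i^2$, and the first assertion follows
from \ref{res}. The displayed cubic is the determinant of this form.

From \eqref{rel} we also get $B'_v+2C'_v=3(H-C_v^\perp)$. Given $t$, choose any
integers $k,m_w$ which produce it, with $m_w=0$ outside $C_v^\perp$. Adding a
large multiple of $3(H-C_v^\perp)$ does not change $t$ and makes $k$ and the
$m_w$ non-negative. By \ref{res} it makes the class effective if the form is
positive definite.

If the algebra were finitely generated, the vectors $t$ which occur would span
a polyhedral cone. By what we have shown, this cone would be the cone of all
$t$ with semidefinite form. But near $(3,3,3,-1)$ the boundary of that cone is
the irreducible cubic above, which is Cayley's nodal cubic. So it is not
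polyhedral.
\qed

\subsection{Other moduli spaces.}
The cross ratios alone already detect the failure of polyhedrality. The use of
a covering curve in the next proof is in the spirit of \cite{Mu}.

\subsection{Theorem.}\label{other}
Let $X$ be a normal projective variety with a dominant rational map to $\cM^0$.
Suppose that all cross ratios extend to morphisms $X\rightarrow\PP^1$. Then the
pseudo-effective cone in $N^1(X)$ is not polyhedral. In particular $X$ is not a
Mori dream space.

\ts
We first compute on $\cC$. By \ref{torus} and \ref{three},
$$
\frac{\phi_{00}}{\phi_{01}}=\frac{a_0(a_2-b_1)}{b_1(a_0-b_2)}
=\frac{[a_0c_1][a_2b_1][b_2c_2]}{[a_2c_2][a_0b_2][b_1c_1]} .
$$
After cancellation, the divisor of zeros of this function on $\cA$ is
$$
D_{y_1-y_3,1}+D_{y_1+y_2,0}+D_{y_2+y_3,-1}.
$$
For a vector of signs $\varepsilon$ put
$Q_\varepsilon=3\sum y_i^2-(\sum\varepsilon_iy_i)^2$. The divisor above has
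class $Q_{(1,-1,1)}$. So this is the image under $\rho$ of $\phi_0^*\cO(1)$. By
the first line of \eqref{sym}, the same holds for $\phi_1$ and $\phi_2$.

Transposing the matrix turns $\phi_0$ into $(p_{k0}q_{k1})_k$. This is again a
cross ratio, seen from $P_2$. By \eqref{sym} its class $S_-$ has
$\rho(S_-)=Q_{(1,1,-1)}$. Interchanging $P_2$ and $P_3$ then gives a cross
ratio whose class $S_+$ has $\rho(S_+)=Q_{(1,1,1)}$. Put
$$
D=S_+-S_-,\qquad\Phi=\sum_i\phi_i^*\cO(1),\qquad
\xi=\tfrac12(1,-1,1)\in L^\vee .
$$
Then $\rho(D)=-4(y_1+y_2)y_3$. The vector $\xi$ is in the kernel of
$\rho(\Phi)$. It is isotropic for $\rho(D)$, but not in its kernel. Hence
$\rho(D+N\Phi)$ is never semidefinite, and $D+N\Phi$ is not pseudo-effective
for any real $N$.

Consider the morphism $\phi=(\phi_0,\phi_1,\phi_2):\cC\rightarrow(\PP^1)^3$.
The vector $\xi$ defines an elliptic curve in $\cA$. By Theorem \ref{main},
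$\cC$ is isomorphic in codimension one to the abelian scheme over a dense open
subset of the base. So a general translate $\Xi$ of this curve is a complete
curve in $\cC$, and the degree of a class on $\Xi$ is the value of its
quadratic form at $\xi$. Thus
$$
\Phi\cdot\Xi=0,\qquad D\cdot\Xi=0,\qquad S_+\cdot\Xi=2 .
$$
By \eqref{prod}, $\phi$ determines $\mu$ and $\chi_2$. The function $\phi_0$ is
not constant on the fibres of $\chi_2$, as its divisor shows. So $\phi$ is
dominant, and the components of its general fibre are curves $\Xi$. For every
$\epsilon>0$ the class $D+\epsilon S_+$ is therefore big relative to $\phi$.
Hence $D+\epsilon S_++N\Phi$ is big for $N$ large.

Let $\Sigma\subset\RR^3$ be the cone of those $(r_1,r_2,r_3)$ for which
$r_1D+r_2S_++r_3\Phi$ is pseudo-effective. Its projection to the first two
coordinates contains $(1,\epsilon)$ for all $\epsilon>0$, but not $(1,0)$. The
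projection is not closed, so $\Sigma$ is not polyhedral.

By hypothesis the classes $D$, $S_+$, $\Phi$ are also defined on $X$. They have
the same pull-backs as the classes on $\cC$ to a resolution of
$X\dashrightarrow\cC$. A class is pseudo-effective if and only if its pull-back
under a surjective morphism of projective varieties is pseudo-effective. So
$\Sigma$ is also the inverse image of the pseudo-effective cone of $X$ under a
linear map. That cone is therefore not polyhedral.
\qed

\subsection{Corollary.}
The following varieties have non-polyhedral pseudo-effective cones and are not
Mori dream spaces:
\begin{enumerate}
\item the stable pair compactification of the moduli space of marked cubic
surfaces with their lines \cite{HKT};
\item Sekiguchi's compactification of the moduli space of marked del Pezzo
surfaces of degree two;
\item every normal projective compactification of the moduli space of marked
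del Pezzo surfaces of degree one on which the cross ratios are morphisms;
\item the normalization of the Chow quotient of $G(r,n)$ by the maximal torus,
for $3\leq r\leq n-3$.
\end{enumerate}

\ts
The first two have surjective morphisms to $\cC$ (\cite{HKT}, \S1). In the
third case, forget two of the eight points. In the last case, the restriction
and projection maps extend to morphisms of Chow quotients (\cite{Ka}, Theorem
1.6.6). They give a surjection onto the Chow quotient of $G(3,6)$. From there
they give morphisms to the Chow quotient $\PP^1$ of $G(2,4)$, which are the
cross ratios. So Theorem \ref{other} applies in each case.
\qed

\subsection{Remark.}
For $r=2$ and $r=n-2$ the Chow quotient is $\overline M_{0,n}$ \cite{Ka}.
Combined with \cite{HT} and \cite{B}, the corollary therefore settles all
cases. For $2\leq r\leq n-2$, the normalized Chow quotient of $G(r,n)$ has a
polyhedral pseudo-effective cone if and only if $\min(r,n-r)=2$ and $n\leq6$.

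\end{document}
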